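\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}

\newcommand{\Pk}{{\sf P}}
\newcommand{\Ex}{{\sf E}}
\newcommand{\Cong}{{\cal C}}
\newcommand{\Dir}{{\cal E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Sharp concentration and occupation time inequalities\\ for random walks on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the conjecture of Lyons, Peres, Sun and Zheng that a transient symmetric finite-range random walk on a Cayley graph spends expected time $O(r^2)$ in a ball of radius $r$. It follows from a sharp bound on the probability of lying in a ball, valid on every infinite transitive graph, which needs neither reversibility, nor moments, nor identically distributed steps. The proof combines an evolving set Cheeger inequality with a regularity theorem for F{\o}lner functions. The optimal $O(r^4)$ volume bound for the wired spanning forest is another consequence.

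\vspace{1ex}
\noindent {\bf Keywords}: random walk, evolving sets, occupation time, F{\o}lner function, approximate group.
\end{abstract}

\section{Introduction}

Given a random walk $X_n$ on an infinite transitive graph, one expects it to spread out at least as fast as a walk on a Euclidean lattice. Lee and Peres \cite{LP13} proved that simple random walk is indeed at least diffusive. Lyons, Peres, Sun and Zheng \cite{LPSZ20} conjectured the stronger statement that a transient, symmetric, finite-range walk on a Cayley graph satisfies
\begin{equation}\label{eqn:conjecture}
\sum_{n\geq 0}\Pr\big(\dist(X_0,X_n)\leq r\big)=O(r^2)\,,
\end{equation}
and they proved the bound $O(r^{5/2})$. Hutchcroft \cite{Hut24} bounded the terms of this sum by means of the isoperimetric and spectral profiles. He deduced \eqref{eqn:conjecture} for groups of superpolynomial growth whose spectral profile is slowly varying, and conjectured that this hypothesis always holds. To our knowledge these are the best previous results.

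We prove \eqref{eqn:conjecture} with no hypothesis on the profile, and for all transitive graphs. More precisely, if the volume grows at least like $r^d$ then
$$
\sup_{y}\,\Pr\big(\dist(y,X_n)\leq r\big)\leq C\,\big(r/\sqrt n\,\big)^d\qquad\textrm{for all } r,n\geq 1\,.
$$
If the growth is superpolynomial then this holds for every $d$, and also
$$
\limsup_{n\to\infty}\,\Pr\big(\dist(X_0,X_n)\leq\epsilon\sqrt n\,\big)\leq 2e^{-c/\epsilon^2}\,.
$$
Both bounds are sharp up to the constants. On a Cayley graph they apply to every irreducible walk, symmetric or not. A version for independent steps with different laws is an analogue of the Kolmogorov--Rogozin concentration inequality.

The method is that of Montenegro \cite{Mon07}, who obtained Cheeger inequalities by measuring how much one step of the evolving set process of Morris and Peres \cite{MP05} decreases a concave function of the size of the set. We start the process from a smallest set of vertex-expansion at most $1/2r$. The square in Cheeger's inequality then produces exactly the time scale $r^2$, provided that much larger sets still have expansion of order $1/r$. Proving this is the main new step. We intersect a set with a random translate of itself. This roughly doubles the expansion, and it makes the set much smaller unless the set resembles an approximate group, a case excluded by the theorem of Breuillard, Green and Tao \cite{BGT12}.

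Section \ref{sec:prelim} collects the facts about evolving sets and approximate groups that we need. Section \ref{sec:cheeger} bounds the probability of a ball in terms of the F{\o}lner function, and Section \ref{sec:folner} shows that this function grows regularly. The two are combined in Section \ref{sec:concentration}, which contains the main result, Theorem \ref{thm:main}, and the proof of \eqref{eqn:conjecture}. In Section \ref{sec:spectral} the same argument shows that the spectral profile is slowly varying up to a constant factor.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be an infinite, connected, locally finite graph, and let $\Gamma$ be a group of automorphisms acting transitively on $V$. We may assume that $\Gamma$ is closed under pointwise convergence, so that it is locally compact and totally disconnected, with compact open vertex stabilizers. For a Cayley graph one can take the underlying discrete group. Fix $o\in V$, write $B(x,r)$ for the closed ball, and let $\beta(r)=|B(o,r)|$. By theorems of Gromov and Trofimov (see \cite[Section 5]{Woe00}), either $\beta(r)\asymp r^d$ for an integer $d\geq1$, or $\beta$ has no polynomial upper bound. In the second case the growth is {\em superpolynomial}. We say $G$ has {\em dimension at least $d$} if its growth is superpolynomial, or polynomial of degree at least $d$.

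A Markov kernel $\Pk$ on $V$ is {\em admissible} if it is doubly stochastic and $\Pk(\gamma x,\gamma y)=\Pk(x,y)$ for all $\gamma\in\Gamma$. Simple random walk is admissible, as is every walk $\Pk(x,y)=\mu(x^{-1}y)$ on a group. Put $p(\Pk)=\min\{\Pk(x,y):\dist(x,y)\leq1\}$, which may be zero. Given admissible kernels $\Pk_1,\ldots,\Pk_n$, let $\Pk^{(k)}=\Pk_1\cdots\Pk_k$ and $p_k=p(\Pk_k)$, and define
$$
W=\sum_{k=1}^n p_k\qquad\textrm{and}\qquad q(r)=\sup_{x,y\in V}\Pk^{(n)}\big(x,B(y,r)\big)\,.
$$

\begin{definition}
For a finite nonempty $A\subset V$ let $\partial A$ be the set of vertices outside $A$ with a neighbor in $A$, and let $\bar A=A\cup\partial A$. The {\em vertex-expansion} of $A$ and the {\em F{\o}lner function} of $G$ are
$$
h(A)=\frac{|\partial A|}{|A|}\qquad\textrm{and}\qquad F(r)=\min\{|A|:h(A)\leq 1/r\}\quad(r\geq1)\,,
$$
where $\min\emptyset=\infty$. The graph is {\em amenable} if $F(r)<\infty$ for all $r$.
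\end{definition}

If $G$ is amenable then $\Gamma$ is unimodular \cite{SW90}. In that case let $m$, or $d\gamma$, be the Haar measure which gives the stabilizer of $o$ mass one. Then for all vertices $x,y$ and all finite $U,U'\subset V$,
\begin{equation}\label{eqn:haar}
m\{\gamma:\gamma x=y\}=1\qquad\textrm{and so}\qquad\int|U\cap\gamma U'|\,d\gamma=|U|\,|U'|\,.
\end{equation}

The following process is from \cite{MP05}, and its congestion is the $f$-congestion of \cite{Mon07} for $f(a)=\sqrt a$.

\begin{definition}
Given an admissible $\Pk$, a finite $S\subset V$ and $u\in(0,1]$, let
$$
S_u=\Big\{y\in V:\sum_{x\in S}\Pk(x,y)\geq u\Big\}\,.
$$
The {\em evolving set process} $S_0,S_1,\ldots,S_n$ obtains $S_k$ from $S_{k-1}$ by this rule, using $\Pk_k$ and an independent uniform $u$. The {\em congestion} of a nonempty set $S$ is $\Cong(S)=\int_0^1\sqrt{|S_u|/|S|}\,du$.
\end{definition}

The probability that $y\in S_u$ is $\sum_{x\in S}\Pk(x,y)$. By induction this gives the two basic identities of \cite{MP05}:
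\begin{equation}\label{eqn:evolving}
\Pr(y\in S_k)=\sum_{x\in S_0}\Pk^{(k)}(x,y)\qquad\textrm{and}\qquad\Ex|S_k|=|S_0|\,.
\end{equation}

Next is Montenegro's vertex-expansion bound \cite[Section 4.2]{Mon07}, in the form that we use. We include the short proof, which does not involve reversibility.

\begin{lemma}\label{lem:vertex}
Always $\Cong(S)\leq1$. If $R\geq1$ and $h(S)\geq1/R$ then $\displaystyle\Cong(S)\leq1-\frac{p(\Pk)}{12R^2}$.
\end{lemma}

\begin{proof}
The variable $Z=|S_u|/|S|$ has mean one, so $\Cong(S)=1-\frac12\,\Ex(\sqrt Z-1)^2$. If $u\leq p(\Pk)$ then $S_u\supset\bar S$, and so $\sqrt Z-1\geq\sqrt{1+1/R}-1\geq1/((1+\sqrt2)R)$. Finally, $2(1+\sqrt2)^2<12$.
\end{proof}

The last ingredient is a consequence of known theorems on approximate groups. These are stated in the Appendix, where the lemma is deduced.

\begin{lemma}\label{lem:approximate}
For each $\epsilon>0$ there is a $\delta>0$ with the following property. Suppose $\Gamma$ is unimodular and $X\subset\Gamma$ is a nonempty compact open set with $\int m(X\cap\gamma X)^2\,d\gamma\geq\epsilon\,m(X)^3$. Then there are $g\in\Gamma$, an open subgroup $L$, and a compact open normal subgroup $N$ of $L$, such that $L/N$ is nilpotent and $m(X\cap Lg)\geq\delta\,m(X)$.
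\end{lemma}

\section{A Cheeger Inequality for Balls}\label{sec:cheeger}

On a finite state space the largest congestion bounds the rate of convergence \cite{Mon07}. On an amenable graph the congestion of large sets can be arbitrarily close to one. However, $|S_k|$ is a martingale, so large sets contribute little.

\begin{lemma}\label{lem:recursion}
Let $S_0$ be finite and nonempty, and let $y_k=\Ex\sqrt{|S_k|/|S_0|}\in(0,1]$. Then $\|\one_{S_0}\Pk^{(k)}\|_2\leq y_k\sqrt{|S_0|}$, and for every $R\geq1$,
\begin{equation}\label{eqn:recursion}
y_k\leq y_{k-1}-\frac{p_k}{12R^2}\,(y_{k-1}-\theta)\qquad\textrm{where}\qquad\theta=\sqrt{|S_0|/F(R)}\,.
\end{equation}
In particular $y_n\leq e^{-W/12R^2}+\theta$.
\end{lemma}

\begin{proof}
By \eqref{eqn:evolving}, $\|\one_{S_0}\Pk^{(k)}\|_2=\|\Ex\one_{S_k}\|_2\leq\Ex\sqrt{|S_k|}$. Let $Z=|S_{k-1}|/|S_0|$. Every nonempty set of size less than $F(R)$ has expansion greater than $1/R$, so Lemma \ref{lem:vertex} gives
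$$
y_k\leq y_{k-1}-\frac{p_k}{12R^2}\,\Ex\big[\sqrt Z\,;\ |S_{k-1}|<F(R)\big]\,.
$$
On the complementary event $\sqrt Z\leq\theta Z$, and $\Ex Z=1$. This proves \eqref{eqn:recursion}. It says that $y_k-\theta\leq(1-p_k/12R^2)(y_{k-1}-\theta)$, and the last claim follows by iteration.
\end{proof}

Starting from a single vertex and summing over a ball would cost a factor $\beta(r)$, which can be exponential in $r$. Starting from a set of small expansion costs only a factor of two.

\begin{theorem}\label{thm:cheeger}
If $G$ is amenable then for all $r,R\geq1$,
\begin{equation}\label{eqn:two-terms}
q(r)\leq2e^{-W/12R^2}+2\sqrt{F(2r)/F(R)}\,.
\end{equation}
Suppose in addition that for some $d>0$ and $\kappa\in(0,1]$,
\begin{equation}\label{eqn:regular}
F(R)\geq\kappa\,(R/\rho)^d\,F(\rho)\qquad\textrm{whenever }R\geq\rho\geq1\,.
\end{equation}
Then $q(r)\leq C(\kappa,d)\,(r/\sqrt W)^d$ for all $r\geq1$.
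\end{theorem}

\begin{proof}
Choose $A$ with $h(A)\leq1/2r$ and $|A|=F(2r)$. If $v,v'$ are adjacent, $\gamma v\in A$ and $\gamma v'\notin A$, then $\gamma v'\in\partial A$. By \eqref{eqn:haar} the set of such $\gamma$ has measure at most $|\partial A|$. Summing along a geodesic gives
\begin{equation}\label{eqn:overlap}
m\{\gamma:\gamma y\in A,\ \gamma z\in A\}\geq|A|-r\,|\partial A|\geq|A|/2\qquad\textrm{if }\dist(y,z)\leq r\,.
\end{equation}
Multiply by $\Pk^{(n)}(x,z)$, sum over $z$, and use the invariance of $\Pk^{(n)}$:
$$
\frac{|A|}{2}\,\Pk^{(n)}\big(x,B(y,r)\big)\leq\int\one_A(\gamma y)\,\Pk^{(n)}(\gamma x,A)\,d\gamma=\sum_{b\in V}w(b)\,\Pk^{(n)}(b,A)\,,
$$
where $w(b)=m\{\gamma:\gamma x=b,\ \gamma y\in A\}$. These weights lie in $[0,1]$ and add up to $|A|$. The sum is therefore at most the sum of the $|A|$ largest values of $\Pk^{(n)}(\cdot,A)$, and so
\begin{equation}\label{eqn:sets}
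q(r)\leq\frac{2}{|A|}\,\sup_{|S_0|=|A|}\big\langle\one_{S_0}\Pk^{(n)},\one_A\big\rangle\,.
\end{equation}
Cauchy--Schwarz and Lemma \ref{lem:recursion} now give \eqref{eqn:two-terms}.

Assume \eqref{eqn:regular}, and let $|S_0|=F(2r)$. At step $k$ apply \eqref{eqn:recursion} with $R=2r\,\big(4/(\kappa y_{k-1}^2)\big)^{1/d}\geq 2r$. Then $\theta\leq y_{k-1}/2$, so
$$
y_k\leq y_{k-1}\Big(1-c\,p_k\,y_{k-1}^{4/d}/r^2\Big)\qquad\textrm{where}\qquad c=(\kappa/4)^{2/d}/96\,.
$$
Since $(1-s)^{-4/d}\geq1+4s/d$, we get $y_k^{-4/d}\geq y_{k-1}^{-4/d}+4c\,p_k/(d\,r^2)$. Hence
\begin{equation}\label{eqn:half}
\|\one_{S_0}\Pk^{(j)}\|_2\leq\sqrt{|S_0|}\,\left(\frac{d\,r^2}{4c\,(p_1+\cdots+p_j)}\right)^{d/4}\,.
\end{equation}
The claim is trivial if $W\leq4$. Otherwise choose $j$ so that $\sum_{k\leq j}p_k$ and $\sum_{k>j}p_k$ are both at least $W/4$. The inner product in \eqref{eqn:sets} is at most $\|\one_{S_0}\Pk^{(j)}\|_2\,\|\Pk_{j+1}\cdots\Pk_n\one_A\|_2$. The transpose of $\Pk_k$ is admissible with the same value of $p$, so \eqref{eqn:half} bounds both factors.
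\end{proof}

\begin{remark}
The use of F{\o}lner sets to reduce small-ball probabilities to a profile is due to Hutchcroft \cite{Hut24}, whose inequality for symmetric walks is a close relative of \eqref{eqn:two-terms}. The averaging in \eqref{eqn:overlap} goes back to Coulhon and Saloff-Coste \cite{CS93}, and the proof of \eqref{eqn:half} is a variant of the heat kernel argument of \cite{MP05}.
\end{remark}

\section{Regularity of the F{\o}lner Function}\label{sec:folner}

In this section $G$ is amenable, and our aim is \eqref{eqn:regular}. A lower bound on $F$ does not suffice, since a rapidly growing function can be nearly constant on long intervals. We study the {\em self-overlap}
$$
\sigma(A)=\frac1{|A|^3}\int|A\cap\gamma A|^2\,d\gamma\,.
$$

\begin{lemma}\label{lem:self-overlap}
Suppose $G$ has superpolynomial growth. For every $\epsilon>0$ there is an $\eta>0$ such that $h(A)\leq\eta$ implies $\sigma(A)<\epsilon$.
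\end{lemma}

\begin{proof}
Take $\delta$ from Lemma \ref{lem:approximate}, and let $j=\lceil4/\delta\rceil$ and $\eta=\delta/2j$. Suppose $h(A)\leq\eta$ and $\sigma(A)\geq\epsilon$. The set $X=\{\gamma:\gamma o\in A\}$ is compact and open, with $m(X)=|A|$ and $m(X\cap\gamma X)=|A\cap\gamma A|$. Let $g,L,N$ be given by Lemma \ref{lem:approximate}, and define
$$
w(x)=m\{\gamma\in L:\gamma x\in A\}\,.
$$
Then $w(go)=m(X\cap Lg)\geq\delta|A|$. By \eqref{eqn:haar} we have $w(x)\leq|A\cap Lx|$. If $x,x'$ are adjacent then $w(x)-w(x')\leq m\{\gamma:\gamma x'\in\partial A\}=|\partial A|$.

Suppose $L$ has infinitely many orbits on $V$. The graph of orbits is then infinite, connected and locally finite, so there is a path $go=x_1,x_2,\ldots,x_j$ in $G$ whose vertices lie in distinct orbits. Along it $w(x_i)\geq(\delta-j\eta)|A|=\delta|A|/2$, which gives the contradiction
$$
|A|\geq\sum_{i=1}^j|A\cap Lx_i|\geq j\delta|A|/2\geq2|A|\,.
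$$

Thus $L$ has finitely many orbits. The orbits of $N$ are finite and are permuted by $L$, so they have bounded diameter, and the graph of $N$-orbits is quasi-isometric to $G$. The discrete group $L/N$ acts on that graph with finite stabilizers and finitely many orbits. By the \v{S}varc--Milnor lemma, $L/N$ is finitely generated and quasi-isometric to $G$. As $L/N$ is nilpotent, $G$ has polynomial growth, which is again a contradiction.
\end{proof}

Passing from an approximate group to a subgroup of finite index in this way is familiar from the extensions of Gromov's theorem in \cite{Hru12,BGT12}. The next proof intersects random translates, a standard device in additive combinatorics.

\begin{theorem}\label{thm:folner}
If $G$ is amenable and has superpolynomial growth then $F(3r)/F(r)\to\infty$ as $r\to\infty$.
\end{theorem}

\begin{proof}
Fix $K\geq1$. Choose $A$ with $h(A)\leq1/3r$ and $|A|=F(3r)$. By Lemma \ref{lem:self-overlap}, $K\sigma(A)<1/9$ once $r$ is large. Let $A_\gamma=A\cap\gamma A$. A vertex of $\partial A_\gamma$ lies in both $\bar A$ and $\gamma\bar A$, and outside one of $A$ and $\gamma A$. Hence $\partial A_\gamma\subset(\partial A\cap\gamma\bar A)\cup(\bar A\cap\gamma\,\partial A)$, where $\partial\emptyset=\emptyset$. By \eqref{eqn:haar},
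$$
r\int|\partial A_\gamma|\,d\gamma\leq2r\,|\partial A|\,|\bar A|\leq\frac23\cdot\frac43\,|A|^2=\frac89\,|A|^2\,.
$$
It follows that
$$
\int\left(r\,|\partial A_\gamma|+\frac{K\,|A_\gamma|^2}{|A|}\right)d\gamma\leq\left(\frac89+K\sigma(A)\right)|A|^2<|A|^2=\int|A_\gamma|\,d\gamma\,.
$$
For some $\gamma$ the integrand on the left is therefore strictly less than $|A_\gamma|$. This $A_\gamma$ is nonempty, with $h(A_\gamma)<1/r$ and $|A_\gamma|<|A|/K$. Thus $F(r)<F(3r)/K$.
\end{proof}

\begin{corollary}\label{cor:regular}
If $G$ is amenable and has dimension at least $d$, then \eqref{eqn:regular} holds for some $\kappa>0$.
\end{corollary}

\begin{proof}
In the superpolynomial case $F(3r)\geq3^dF(r)$ for all $r\geq r_0$, for some $r_0\geq 1$. As $F$ is non-decreasing, \eqref{eqn:regular} holds with $\kappa=(3r_0)^{-d}$.

If $\beta(r)\asymp r^{d'}$ with $d'\geq d$, it suffices to check the well-known estimate $F(r)\asymp r^{d'}$. The left side of \eqref{eqn:overlap} sums to $|A|^2$ over all $z\in V$, so $F(2r)\geq\beta(r)/2$. For the upper bound let $D=\sup_M\beta(2M)/\beta(M)$ and $M=\lceil r\log_2D\rceil$. If $h(B(o,i))>1/r$ for all integers $M\leq i<2M$, then $\beta(2M)/\beta(M)>(1+1/r)^M\geq D$, which is impossible. Hence $F(r)\leq\beta(2M)$.
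\end{proof}

\section{Concentration Inequalities}\label{sec:concentration}

We now drop the assumption of amenability, and treat first an arbitrary sequence of kernels and then a single walk.

\subsection{Independent steps}

\begin{theorem}\label{thm:main}
Let $G$ be an infinite transitive graph of dimension at least $d$. There is a constant $C=C(G,d)$ such that, for all admissible kernels $\Pk_1,\ldots,\Pk_n$ and all $r\geq1$,
\begin{equation}\label{eqn:main}
\sup_{x,y\in V}\,(\Pk_1\cdots\Pk_n)\big(x,B(y,r)\big)\leq C\left(\frac{r}{\sqrt W}\right)^d\qquad\textrm{where}\qquad W=\sum_{k=1}^np(\Pk_k)\,.
\end{equation}
If the growth is superpolynomial then there is also a function $\omega(r)\to0$, depending only on $G$, such that
\begin{equation}\label{eqn:gaussian}
\sup_{x,y\in V}\,(\Pk_1\cdots\Pk_n)\big(x,B(y,r)\big)\leq2\,e^{-W/432r^2}+\omega(r)\,.
\end{equation}
\end{theorem}

\begin{proof}
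Suppose $G$ is amenable. Then \eqref{eqn:main} follows from Theorem \ref{thm:cheeger} and Corollary \ref{cor:regular}. For \eqref{eqn:gaussian} take $R=6r$ in \eqref{eqn:two-terms}. By Theorem \ref{thm:folner}, $\omega(r)=2\sqrt{F(2r)/F(6r)}$ tends to zero.

If $G$ is not amenable then $F(R_0)=\infty$ for some $R_0$. Lemma \ref{lem:recursion} with $S_0=\{x\}$ and $\theta=0$ gives $q(r)\leq\beta(r)\,e^{-W/12R_0^2}$. Since $\log\beta(r)=O(r)$, there is an $r_0$ such that this is at most $e^{-W/432r^2}$ whenever $r\geq r_0$ and $W\geq r^2$. If $W\leq r^2$ then $2e^{-W/432r^2}>1$. So for $r\geq r_0$ we have \eqref{eqn:gaussian} with $\omega(r)=0$, and this implies \eqref{eqn:main}. For smaller $r$ use $q(r)\leq q(r_0)$ and $\omega(r)=1$.
\end{proof}

\begin{remark}
The proof gives no explicit value for $C$ or $\omega$, because the bounds in \cite{BGT12} are not explicit. We do not claim that they depend only on the degree of $G$.
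\end{remark}

\subsection{Occupation times}

For a single walk the condition $p(\Pk)>0$ can be replaced by irreducibility.

\begin{corollary}\label{cor:single}
Let $\Pk$ be an irreducible admissible kernel on a graph of dimension at least $d$. There is a $C<\infty$ such that
$$
\Pk^n\big(x,B(y,r)\big)\leq C\,(r/\sqrt n\,)^d\qquad\textrm{for all }x,y\in V\textrm{ and }r,n\geq1\,.
$$
If the growth is superpolynomial then there is a $c>0$ such that, for all $\epsilon>0$,
$$
\limsup_{n\to\infty}\,\sup_{x,y\in V}\Pk^n\big(x,B(y,\epsilon\sqrt n\,)\big)\leq2e^{-c/\epsilon^2}\,.
$$
\end{corollary}

\begin{proof}
Let $t$ be the period of $\Pk$, with cyclic classes $V_1,\ldots,V_t$. The group $\Gamma$ permutes the classes, and the stabilizer of $V_i$ is transitive on $V_i$. By transitivity $D=\max_i\dist(x,V_i)$ does not depend on $x$. Form a graph $G_i$ on $V_i$ by joining distinct vertices at distance at most $2D+1$. The graphs $G_i$ are isomorphic to each other, connected, and quasi-isometric to $G$, so they have the same growth as $G$. Moreover $\dist_{G_i}\leq\dist$ on $V_i$, as one sees by moving each vertex of a geodesic to a nearest point of $V_i$. In particular $B(y,r)\cap V_i$ lies in a ball of $G_i$ of radius $2r$.

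The restriction of $\Pk^t$ to $V_i$ is irreducible and aperiodic. Hence, for a suitable multiple $\ell$ of $t$, the restriction of $\Pk^\ell$ is admissible on $G_i$ with some value $p>0$. Write $n=j+k\ell$ with $0\leq j<\ell$, condition on the position at time $j$, and apply Theorem \ref{thm:main} on $G_i$ with $W=kp$.
\end{proof}

\begin{corollary}\label{cor:occupation}
If $G$ has dimension at least $3$ and $\Pk$ is irreducible and admissible, then there is a $C<\infty$ such that
$$
\sum_{n\geq0}\Pk^n\big(x,B(y,r)\big)\leq C\,r^2\qquad\textrm{for all }x,y\in V\textrm{ and }r\geq1\,.
$$
In particular, \eqref{eqn:conjecture} holds for every transient, irreducible, symmetric, finite-range invariant walk on a transitive graph.
\end{corollary}

\begin{proof}
Bound the terms with $n\leq r^2$ by one, and the others by $Cr^3n^{-3/2}$. For the last statement, a symmetric finite-range walk is recurrent when $\beta(r)=O(r^2)$ \cite{Woe00}, so transience forces dimension at least $3$.
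\end{proof}

\begin{example}
Simple random walk on ${\mathbb Z}^d$ shows that the first bound of Corollary \ref{cor:single} is sharp, and when $d\geq3$ it shows that Corollary \ref{cor:occupation} is sharp.

For the second bound of Corollary \ref{cor:single} consider the lamplighter group ${\mathbb Z}_2\wr{\mathbb Z}$, generated by a move and a flip. It has exponential growth. The lamplighter stays in $[-\ell,\ell]$ for $n$ steps with probability at least $e^{-Cn/\ell^2}$, and on this event $\dist(X_0,X_n)\leq8\ell+1$. The upper limit is therefore at least $e^{-C'/\epsilon^2}$.
\end{example}

\subsection{Spanning forests}

Let $T_o$ be the component of $o$ in the wired uniform spanning forest of $G$. For Cayley graphs it was shown in \cite{LPSZ20} that $\Ex|T_o\cap B(o,r)|=O(r^{11/2})$. Their reduction to random walk now gives the exponent which holds in ${\mathbb Z}^d$ for $d\geq4$.

\begin{corollary}
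On every infinite transitive graph, $\Ex|T_o\cap B(o,r)|=O(r^4)$.
\end{corollary}

\begin{proof}
This is trivial if $\beta(r)=O(r^4)$. Otherwise $G$ has dimension at least $5$, and simple random walk $\Pk$ is transient. By Wilson's method rooted at infinity \cite{BLPS01}, $\Pr(x\in T_o)$ is at most the probability that independent walks from $o$ and $x$ intersect. This is at most the expected number of intersections, $\sum_n(n+1)\Pk^n(o,x)$. Sum over $x\in B(o,r)$ and apply Corollary \ref{cor:single} with $d=5$.
\end{proof}

\section{Bounding the spectral profile}\label{sec:spectral}

The spectral profile was not needed above, but the proof of Theorem \ref{thm:folner} applies to it once intersections of sets are replaced by products of functions. Let $\Dir(f)=\sum_{\{x,y\}\in E}(f(x)-f(y))^2$ and
$$
\Lambda(n)=\inf\big\{\Dir(f)/\|f\|_2^2:\ 0<|\operatorname{supp}f|\leq n\big\}\,.
$$

\begin{theorem}\label{thm:spectral}
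If $G$ has superpolynomial growth and $K\geq1$, then $\Lambda(n/K)\leq256\,\Lambda(n)$ for all sufficiently large $n$.
\end{theorem}

\begin{proof}
If $G$ is not amenable then $\Lambda$ decreases to a positive limit, and the claim is clear. Otherwise $\lambda=2\Lambda(n)$ tends to zero. Choose $f\geq0$ with $\|f\|_2=1$, support of size at most $n$, and $\Dir(f)\leq\lambda$. Let $\theta=\sqrt{K/n}$, so that $|\{f>\theta\}|\leq n/K$. If $\|(f-\theta)_+\|_2\geq1/2$ then $\Lambda(n/K)\leq4\lambda$. We may therefore assume that $\|f\wedge\theta\|_2\geq1/2$.

If $\Delta$ is the degree of $G$ then $\sum_{\{x,y\}\in E}|f(x)-f(y)|\leq\sqrt{\Delta n\lambda}$. By the co-area formula there is a $\tau\in(0,1/(4\sqrt n))$ for which $A=\{f>\tau\}$ has $|\partial A|\leq4n\sqrt{\Delta\lambda}$. The function $g=(f\wedge\theta-\tau)_+$ is supported in $A$ and satisfies $\|g\|_2\geq1/4$, so $\Dir(g)\leq16\lambda\|g\|_2^2$. We are done if $|A|\leq n/K$. Otherwise $h(A)\leq4K\sqrt{\Delta\lambda}$, and for large $n$ Lemma \ref{lem:self-overlap} gives $256K^3\sigma(A)<1/2$.

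Let $g_\gamma(x)=g(x)\,g(\gamma^{-1}x)$, which is supported in $A\cap\gamma A$. From \eqref{eqn:haar} and the inequality $(ab-a'b')^2\leq(a-a')^2(b^2+b'^2)+(a^2+a'^2)(b-b')^2$ we get
$$
\int\|g_\gamma\|_2^2\,d\gamma=\|g\|_2^4\qquad\textrm{and}\qquad\int\Dir(g_\gamma)\,d\gamma\leq4\,\Dir(g)\,\|g\|_2^2\leq64\lambda\,\|g\|_2^4\,.
$$
Also $\|g_\gamma\|_2^2\leq\theta^4|A\cap\gamma A|$, so that
$$
\frac Kn\int|A\cap\gamma A|\,\|g_\gamma\|_2^2\,d\gamma\leq K^3\sigma(A)<\frac12\,\|g\|_2^4\,.
$$
Hence for some $\gamma$,
$$
\frac{\Dir(g_\gamma)}{128\lambda}+\frac Kn\,|A\cap\gamma A|\,\|g_\gamma\|_2^2<\|g_\gamma\|_2^2\,.
$$
This $g_\gamma$ shows that $\Lambda(n/K)\leq128\lambda$.
\end{proof}

\begin{remark}
The constant does not depend on $K$, so $\Lambda$ is slowly varying up to a constant factor. We have not shown that $\Lambda(n/K)/\Lambda(n)\to1$.
\end{remark}

\section*{Appendix}

It remains to prove Lemma \ref{lem:approximate}. A {\em $K$-approximate group} in a locally compact group is an open, precompact, symmetric set $H$ containing the identity, such that $H^2$ is covered by $K$ left translates of $H$. We use three theorems.

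\begin{enumerate}
\item[(A)] (The Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao08}.) For each $\epsilon>0$ there is a $K$ such that the following holds. If $X,Y$ are nonempty open precompact subsets of a unimodular locally compact group and $\|\one_X*\one_Y\|_2^2\geq\epsilon\,m(X)^{3/2}m(Y)^{3/2}$, then $m(X\cap xH)\geq m(X)/K$ for some element $x$ and some $K$-approximate group $H$.

\item[(B)] (\cite[Theorem 1.9]{Car15}; see also \cite{TT21}.) A $K$-approximate group in a locally compact group is covered by $O_K(1)$ left cosets of a closed subgroup $L_0$ which has a compact normal subgroup $N_0$ such that $L_0/N_0$ is a Lie group.

\item[(C)] (\cite[Theorem 1.6]{BGT12}.) A $K$-approximate group in a discrete group is covered by $O_K(1)$ left cosets of a subgroup which has a finite normal subgroup with nilpotent quotient.
\end{enumerate}

For Cayley graphs (B) is not needed, since one can take $L_0=\Gamma$ and $N_0$ trivial.

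\begin{proof}[Proof of Lemma \ref{lem:approximate}]
Since $m(X\cap\gamma X)=\one_X*\one_{X^{-1}}(\gamma)$, statement (A) provides $x$ and a $K$-approximate group $H$ with $m(X\cap xH)\geq m(X)/K$, where $K$ depends only on $\epsilon$. Take $L_0$ and $N_0$ from (B). Finitely many cosets of the closed subgroup $L_0$ cover an open set, so $L_0$ is open. It has arbitrarily small open subgroups, because $\Gamma$ is totally disconnected. The same is then true of the Lie group $L_0/N_0$, which must be discrete. Thus $N_0$ is open.

Let $H_0=H^2\cap L_0$. If $z\in H\cap aL_0$ then $H\cap aL_0\subset zH_0$, so $O_K(1)$ left translates of $H_0$ cover $H$. Similarly, if $z\in aH\cap L_0$ then $aH\cap L_0\subset zH_0$. As $H_0^2\subset H^4\cap L_0$, and $K^3$ translates of $H$ cover $H^4$, it follows that $H_0$ is a $K^3$-approximate group in $L_0$. So is its image in the discrete group $L_0/N_0$.

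Apply (C) to this image and take preimages. This gives an open subgroup $L_1$ with a compact open normal subgroup $N_1$, such that $L_1/N_1$ is nilpotent and $O_K(1)$ left cosets of $L_1$ cover $H_0$. Then $O_K(1)$ left cosets of $L_1$ cover $xH$ as well. One of them, $gL_1$, satisfies $m(X\cap gL_1)\geq\delta\,m(X)$ with $\delta>0$ depending only on $\epsilon$. Finally let $L=gL_1g^{-1}$ and $N=gN_1g^{-1}$, so that $Lg=gL_1$.
\end{proof}

\end{document}
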